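\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainlemma}{Main lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert #1\rvert}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}%
  {\normalfont\bfseries}}
\makeatother

\title{Three-query locally decodable codes over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A code is locally decodable with $q$ queries if each of the $k$ message symbols can be recovered by reading $q$ symbols of a corrupted codeword. Linear codes with two queries have exponential length over every field. Efremenko found three-query codes of subexponential length in characteristic two, by means of an identity between roots of unity that has no analogue in characteristic zero. Over the real or complex numbers, the shortest three-query codes we know of had length $\exp(O(\sqrt{k}))$. We construct linear three-query codes of length $\exp\exp((\log k)^{4/5+o(1)})$ over every field, and in fact over every abelian group. Each codeword symbol is a sum of message symbols, and the decoder performs one addition and one subtraction. The construction works modulo $6$. We also show that complex character codes with a prime-power modulus need length $\exp(\Omega(\sqrt{k}))$.
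\end{abstract}

\maketitle

\section{Introduction}

An error-correcting code lets one recover a message from a damaged codeword. A locally decodable code, introduced by Katz and Trevisan \cite{KT}, lets one recover any chosen symbol of the message while looking at only a few symbols of the damaged codeword. The central question is how long such a code must be.

The subexponential codes with a constant number of queries are the matching vector codes of Yekhanin \cite{Yekhanin} and Efremenko \cite{Efremenko}; see also \cite{Raghavendra,DGY}. Efremenko's codes come from Grolmusz's set systems with restricted intersections modulo a composite number \cite{Grolmusz}. With four queries, his method works equally well over finite fields and over $\CC$. With three queries, it depends on an arithmetic coincidence in a particular finite field. In this paper we ask whether any such coincidence is needed, and in particular whether three queries suffice in characteristic zero.

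Let $\Gamma$ be an abelian group. A map $C\colon\Gamma^k\to\Gamma^N$ is a \emph{$(q,\delta,\varepsilon)$-locally decodable code} of length $N$ if there is a randomized decoder with the following properties. Given $i\in[k]:=\{1,\dotsc,k\}$ and a word $y\in\Gamma^N$ that differs from $C(x)$ in at most $\delta N$ positions, the decoder
\begin{itemize}
  \item reads at most $q$ symbols of $y$, and
  \item outputs $x_i$ with probability at least $1-\varepsilon$.
\end{itemize}
When $\Gamma$ is a field and $C$ is a linear map, the code is \emph{linear}. In the bounds quoted below, $\delta$ and $\varepsilon$ are small positive constants. All logarithms are to base $2$.

\paragraph{Known bounds.}
Dvir and Shpilka \cite{DS} proved that linear two-query codes have length $2^{\Omega(k)}$ over every field. For three queries, Woodruff \cite{Woodruff} proved the lower bound $\Omega(k^2)$ over every field.

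In characteristic two, Efremenko \cite{Efremenko} constructed three-query codes of length
\begin{equation}\label{eq:efremenko}
  \exp\exp\Bigl(O\bigl(\sqrt{\log k\,\log\log k}\bigr)\Bigr).
\end{equation}
In Grolmusz's families, the inner products of distinct members take three nonzero values. The decoder therefore needs a polynomial that vanishes at three prescribed roots of unity but not at $1$, and it makes one query per monomial. In general such a polynomial has four monomials. Efremenko found one with three monomials over $\FF_{512}$, and further examples in characteristic two appear in \cite{CFLWZ}.

No such trinomial exists over $\CC$; see Remark~\ref{rem:noTrinomial}. To our knowledge, the best upper bound on the length of a linear three-query code in characteristic zero has been
\begin{equation}\label{eq:old}
  \exp\bigl(O(\sqrt{k})\bigr),
\end{equation}
the length of the quadratic Reed--Muller code. It follows from the matching vector method applied to the family of all two-element sets.

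\paragraph{New results.}
We show that three queries give subexponential length over every field. One code with $0$--$1$ coefficients serves all fields at once.

\begin{theorem}\label{thm:code}
For every $k\geq4$ there are sets $S_1,\dotsc,S_N\subseteq[k]$, not necessarily distinct, with
\[
  N\leq\exp\exp\Bigl(O\bigl((\log k)^{4/5}(\log\log k)^{1/5}\bigr)\Bigr)
\]
and with the following property. For each $i\in[k]$ there are $N/18$ pairwise disjoint triples $(\alpha,\beta,\gamma)$ of indices such that
\begin{equation}\label{eq:triple}
  \one_{S_\alpha}-\one_{S_\beta}+\one_{S_\gamma}=\one_{\{i\}}
  \qquad\text{in }\ZZ^k.
\end{equation}
Consequently, for every abelian group $\Gamma$ and every $\delta>0$, the map
\[
  C\colon\Gamma^k\to\Gamma^N,\qquad C(x)_\alpha:=\sum_{j\in S_\alpha}x_j,
\]
is a $(3,\delta,18\delta)$-locally decodable code.
\end{theorem}

In particular, the length is $\exp(k^{o(1)})$ over $\QQ$, over $\RR$, and over $\FF_p$ uniformly in $p$. By the theorem of Dvir and Shpilka, three is therefore the least number of queries for which linear codes of length $\exp(k^{o(1)})$ exist, whatever the field. We do not reach the exponent $1/2$ of \eqref{eq:efremenko}, so in characteristic two Efremenko's codes remain shorter.

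Our construction works modulo $6$. In characteristic two, Yekhanin \cite{Yekhanin} was able to beat \eqref{eq:old} already with a prime modulus. Our second result shows that this is impossible for matching vector codes over $\CC$.

\begin{theorem}\label{thm:pgroup}
Let $p$ be a prime, let $G$ be a finite abelian $p$-group, and let $\chi_1,\dotsc,\chi_k$ be complex characters of $G$. Encode $x\in\CC^k$ as the function $\sum_jx_j\chi_j$ on $G$. Suppose that each coordinate $x_i$ is a fixed linear combination of three values of this function. Then
\[
  \abs{G}\geq2^{\sqrt{2k}-2}.
\]
\end{theorem}

\paragraph{Splitting OR between two characteristics.}
Instead of searching for a sparse polynomial with three prescribed roots, we reduce the number of roots to two. For this we need a superpolynomial family of vectors modulo $6$ whose off-diagonal inner products take only the values $3$ and $4$. Upper bounds for matching vector families with few values have been studied in \cite{BDL,Saraogi}.

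Grolmusz's families rest on a construction of Barrington, Beigel and Rudich \cite{BBR}. They give two low-degree tests, one over $\FF_2$ and one over $\FF_3$, such that every nonzero point of the Boolean cube is detected by at least one test. The three inner products correspond to detection by the first test, by the second, and by both. We eliminate the last possibility.

\begin{mainlemma}[Informal version]
The nonzero points of $\{0,1\}^m$ can be partitioned into two sets, the first of degree $O(m^{4/5})$ over $\FF_2$ and the second of degree $O(m^{4/5})$ over $\FF_3$.
\end{mainlemma}

Away from the origin, each of the two sets must then be recognizable in both characteristics. We arrange this by hiding most of the input from the modulo-$2$ test whenever a modulo-$3$ test detects something. The part that remains visible is selected by the zeros of a Reed--Solomon codeword, and it is small enough to be read in full.

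\paragraph{Paper organization.}
Section~\ref{sec:upper} proves Theorem~\ref{thm:code}. We first collect the facts about degrees that we use, then derive the vectors and the code from the main lemma, and finally prove the lemma in Section~\ref{sec:mainproof}. Section~\ref{sec:lower} proves Theorem~\ref{thm:pgroup}.

\section{The upper bound}\label{sec:upper}

We write $\one[E]$ for the indicator of a condition $E$, and $\ZZ_6$ for $\ZZ/6\ZZ$. A \emph{Boolean function} is a function from $\{0,1\}^m$ to $\{0,1\}\subset\ZZ$.

\subsection{Degrees in two characteristics}

A Boolean function can be read modulo any prime, and its degree depends on the prime.

\begin{definition}
For a prime $p$ and a Boolean function $f$, let $\deg_pf$ be the least degree of a polynomial over $\FF_p$ that agrees with $f$ modulo $p$ on $\{0,1\}^m$.
\end{definition}

The following facts are standard. Part (ii) is the weight test used in \cite{BBR}.

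\begin{proposition}\label{pro:degree}
Let $p$ be a prime, and let $f_1,\dotsc,f_r$ be Boolean functions with $\deg_pf_i\leq d$ for all $i$.
\begin{enumerate}
  \item[(i)] Every Boolean function of the form $\phi(f_1,\dotsc,f_r)$ has $\deg_p$ at most $rd$.
  \item[(ii)] If $P$ is a power of $p$, then $\deg_p\one[P\mid f_1+\dotsb+f_r]\leq(P-1)d$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), write $\phi$ as a multilinear polynomial in $r$ variables and substitute.

For (ii), we claim that every integer $t\geq0$ satisfies
\[
  \one[P\mid t]\equiv\sum_{j=0}^{P-1}(-1)^j\binom{t}{j}\pmod p.
\]
By Lucas's theorem, the right-hand side modulo $p$ depends only on $t\bmod P$. For $0\leq t<P$ it equals $(1-1)^t$, which proves the claim. When $t=f_1+\dotsb+f_r$, the number $\binom{t}{j}$ is the $j$-th elementary symmetric polynomial in $f_1,\dotsc,f_r$, and (ii) follows.
\end{proof}

We can now state the main lemma precisely. Its proof is deferred to Section~\ref{sec:mainproof}.

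\begin{lemma}[Main lemma]\label{lem:main}
Let $h\geq10$ be an integer, and put $m:=h^5$. There are Boolean functions $A$ and $B$ on $\{0,1\}^m$ such that
\[
  A(z)+B(z)=\one[z\neq0]\ \text{ for all }z,\qquad
  \deg_2A\leq7h^4,\qquad \deg_3B\leq7h^4.
\]
\end{lemma}

\subsection{Matching vectors with two values}

We pass from polynomials to vectors as Grolmusz does \cite{Grolmusz}. The function $A$ gives a matrix of low rank modulo $2$, and $B$ gives one of low rank modulo $3$. The two factorizations are then merged by the Chinese remainder theorem, as in \cite{BCZ}.

\begin{proposition}\label{pro:vectors}
For every $k\geq4$ there are vectors $u_1,\dotsc,u_k,v_1,\dotsc,v_k\in\ZZ_6^n$, with
\begin{equation}\label{eq:dimension}
  \log n=O\bigl((\log k)^{4/5}(\log\log k)^{1/5}\bigr),
\end{equation}
such that $u_i\cdot v_i=0$ for all $i$, and $u_i\cdot v_j\in\{3,4\}$ for all $i\neq j$.
\end{proposition}

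\begin{proof}
Let $h\geq10$ be the least integer such that $m:=h^5$ satisfies $m^m\geq k$. Then $m=O(\log k/\log\log k)$. Take $A$ and $B$ from Lemma~\ref{lem:main}, and put $d:=7h^4=7m^{4/5}$.

For words $\xi,\eta\in[m]^m$, define $z(\xi,\eta)\in\{0,1\}^m$ by $z(\xi,\eta)_t:=\one[\xi_t\neq\eta_t]$. Expand $A$ modulo $2$ and $B$ modulo $3$ as multilinear polynomials in the variables $1-z_t$. This gives integers $a_T$ and $b_T$, indexed by the sets $T\subseteq[m]$ with $\abs{T}\leq d$, such that
\begin{align*}
  A(z(\xi,\eta))&\equiv\sum_Ta_T\,\one[\xi|_T=\eta|_T]\pmod2,\\
  B(z(\xi,\eta))&\equiv\sum_Tb_T\,\one[\xi|_T=\eta|_T]\pmod3.
\end{align*}
Take one coordinate for each pair $(T,\sigma)$ with $\abs{T}\leq d$ and $\sigma\in[m]^T$, and define vectors over $\ZZ_6$ by
\[
  u_\xi(T,\sigma):=(3a_T+4b_T)\,\one[\xi|_T=\sigma],
  \qquad
  v_\eta(T,\sigma):=\one[\eta|_T=\sigma].
\]
Then
\[
  u_\xi\cdot v_\eta\equiv3A(z(\xi,\eta))+4B(z(\xi,\eta))\pmod6.
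\]
If $\xi=\eta$, then both $A$ and $B$ vanish. Otherwise exactly one of them equals $1$, and the inner product is $3$ or $4$. Keep any $k$ of the $m^m$ words.

A pair $(T,\sigma)$ is determined by the graph of $\sigma$, which is a subset of $[m]^2$ of size at most $d$. Hence $n\leq(m^2+1)^d$, and $\log n=O(m^{4/5}\log m)$. This gives \eqref{eq:dimension}.
\end{proof}

\subsection{Decoding over the integers}

In a matching vector code \cite{Efremenko,DGY}, the values $3$ and $4$ would be cancelled by the quadratic $(Y-\zeta^3)(Y-\zeta^4)$, where $\zeta$ is a primitive sixth root of unity. We replace $\zeta$ by the generator of the group ring $\ZZ[\ZZ_6]$ and store the coefficients separately. The resulting code involves no roots of unity and no divisions.

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Take the vectors from Proposition~\ref{pro:vectors}. For $w\in\ZZ_6^n$ and $c\in\ZZ_6$, define
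\begin{align*}
  S_{(0,w,c)}&:=\{j\in[k]:c-w\cdot v_j=1\},\\
  S_{(1,w,c)}&:=\{j\in[k]:c-w\cdot v_j\in\{3,4\}\},\\
  S_{(2,w,c)}&:=\{j\in[k]:c-w\cdot v_j=0\}.
\end{align*}
There are $N=18\cdot6^n$ indices, so \eqref{eq:dimension} gives the stated bound on $N$.

Fix $i\in[k]$. For each $w\in\ZZ_6^n$, put $c:=w\cdot v_i$ and consider the triple
\[
  \alpha:=(0,w,c),\qquad\beta:=(1,w+u_i,c),\qquad\gamma:=(2,w+2u_i,c).
\]
Each member of the triple determines $w$. Hence these $6^n=N/18$ triples are pairwise disjoint.

We verify \eqref{eq:triple} at a coordinate $j$. Put $s:=u_i\cdot v_j$ and $t:=c-w\cdot v_j$. Then, with all conditions read in $\ZZ_6$,
\begin{equation}\label{eq:coordinate}
  \one_{S_\alpha}(j)-\one_{S_\beta}(j)+\one_{S_\gamma}(j)
  =\one[t=1]-\one\bigl[t\in\{s+3,s+4\}\bigr]+\one[t=2s].
\end{equation}
If $j=i$, then $s=t=0$, and \eqref{eq:coordinate} equals $1$. If $j\neq i$, there are two cases. For $s=3$ we have $\{s+3,s+4\}=\{0,1\}$ and $2s=0$. For $s=4$ we have $\{s+3,s+4\}=\{1,2\}$ and $2s=2$. In both cases \eqref{eq:coordinate} vanishes for every $t$. This proves \eqref{eq:triple}.

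It follows that $C(x)_\alpha-C(x)_\beta+C(x)_\gamma=x_i$ over any abelian group. The decoder picks one of the $N/18$ triples uniformly at random and outputs $y_\alpha-y_\beta+y_\gamma$. Since the triples are disjoint, at most $\delta N$ of them contain a corrupted position. The probability of error is thus at most $18\delta$.
\end{proof}

\subsection{Proof of the main lemma}\label{sec:mainproof}

We arrange the variables in rows and count at two levels, first within each row and then across the rows. A counter modulo a power of $3$ applied to counters modulo a power of $2$ has sublinear degree in both characteristics. Functions that have low degree in two characteristics at once have been studied in \cite{LiSun,SunEtAl}, and we claim no novelty for this composition. The additional step is the mask $e_i$ below, which lets the two characteristics disagree at exactly one point.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
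Split the $h^5$ variables into $r:=h^3$ rows of length $h^2$, and let $t_i$ be the number of ones in the $i$-th row of $z$. Choose a power $P$ of $2$ and powers $Q,R$ of $3$ with
\[
  h<P\leq2h,\qquad h<Q\leq3h,\qquad h^2<R\leq3h^2.
\]
Thus $PQ>h^2$ and $PR>r$. For $i\in[r]$, put
\[
  a_i:=\one[P\nmid t_i],\qquad b_i:=\one[Q\nmid t_i],
\]
and write $b:=(b_1,\dotsc,b_r)$. Proposition~\ref{pro:degree} gives
\begin{equation}\label{eq:rows}
  \deg_2a_i\leq2h,\qquad\deg_3a_i\leq h^2,\qquad
  \deg_2b_i\leq h^2,\qquad\deg_3b_i\leq3h.
\end{equation}

\smallskip
\noindent\emph{The mask.}
The polynomials over $\FF_{2^h}$ of degree less than $h^2$ form an $\FF_2$-vector space of dimension $h^3=r$. Fix an $\FF_2$-linear bijection $\beta\mapsto\pi_\beta$ from $\FF_2^r$ onto this space. Since $h\geq10$, we have $r\leq2^h$, so we may choose distinct points $\theta_1,\dotsc,\theta_r\in\FF_{2^h}$. For $\beta\in\{0,1\}^r$, let
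\[
  E(\beta):=\{i\in[r]:\pi_\beta(\theta_i)=0\}.
\]
A nonzero polynomial has no more roots than its degree, so
\begin{equation}\label{eq:mask}
  E(0)=[r],\qquad\abs{E(\beta)}<h^2\quad\text{for }\beta\neq0.
\end{equation}
Put $e_i:=\one[i\in E(b)]$. The condition $\pi_b(\theta_i)=0$ says that $h$ linear forms over $\FF_2$ vanish at $b$. Hence $e_i$ is a polynomial of degree at most $h$ over $\FF_2$ in $b_1,\dotsc,b_r$, and \eqref{eq:rows} gives
\begin{equation}\label{eq:maskDegree}
  \deg_2e_i\leq h^3.
\end{equation}

\smallskip
\noindent\emph{The two functions.}
Define the Boolean functions
\[
  U:=\one\Bigl[R\Bigm|\sum_{i=1}^ra_i\Bigr],
  \qquad
  V:=\one\Bigl[P\Bigm|\sum_{i=1}^re_ia_i\Bigr],
\]
and set
\[
  A:=1-UV,\qquad B:=UV\cdot\one[b\neq0].
\]
Then $A+B=1-UV\cdot\one[b=0]$. We must therefore show that $U=V=1$ and $b=0$ hold together if and only if $z=0$.

All three conditions hold at $z=0$. Conversely, suppose that they hold. As $b=0$, every $e_i$ equals $1$ by \eqref{eq:mask}. Hence $\sum_ia_i$ is divisible by both $R$ and $P$. This sum is at most $r<PR$, so every $a_i$ is zero. Now each $t_i$ is divisible by both $P$ and $Q$, and $t_i\leq h^2<PQ$. Thus $z=0$.

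\smallskip
\noindent\emph{The degree of $A$ over $\FF_2$.}
The function $U$ depends only on $a_1,\dotsc,a_r$. By Proposition~\ref{pro:degree}(i) and \eqref{eq:rows},
\[
  \deg_2U\leq r\cdot2h=2h^4.
\]
By \eqref{eq:rows} and \eqref{eq:maskDegree}, we have $\deg_2(e_ia_i)\leq h^3+2h\leq2h^3$. Since $P$ is a power of $2$, Proposition~\ref{pro:degree}(ii) gives
\[
  \deg_2V\leq(P-1)\cdot2h^3\leq4h^4.
\]
Hence $\deg_2A\leq6h^4$.

\smallskip
\noindent\emph{The degree of $B$ over $\FF_3$.}
Splitting according to the value of $b$, we obtain
\begin{equation}\label{eq:split}
  B=\sum_{\beta\in\{0,1\}^r\setminus\{0\}}\one[b=\beta]\cdot U\cdot V_\beta,
  \qquad\text{where }
  V_\beta:=\one\Bigl[P\Bigm|\sum_{i\in E(\beta)}a_i\Bigr].
\end{equation}
We bound the three factors of each summand using \eqref{eq:rows}. The first depends only on $b_1,\dotsc,b_r$, so Proposition~\ref{pro:degree}(i) gives
\[
  \deg_3\one[b=\beta]\leq r\cdot3h=3h^4.
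\]
Since $R$ is a power of $3$, Proposition~\ref{pro:degree}(ii) gives
\[
  \deg_3U\leq(R-1)h^2\leq3h^4.
\]
Finally, $\beta\neq0$, so by \eqref{eq:mask} the function $V_\beta$ depends on fewer than $h^2$ of the $a_i$. Proposition~\ref{pro:degree}(i) then gives
\[
  \deg_3V_\beta\leq h^2\cdot h^2=h^4.
\]
Every summand of \eqref{eq:split} thus has degree at most $7h^4$ over $\FF_3$, and so does $B$.
\end{proof}

\section{The lower bound}\label{sec:lower}

The proof of Theorem~\ref{thm:pgroup} has a geometric step and an algebraic step. The first shows that a three-query decoder over $\CC$ can cancel at most two values. The second bounds families with two values modulo a prime power.

\subsection{Three queries cancel at most two values}

\begin{lemma}\label{lem:twoValues}
Let $\chi_1,\dotsc,\chi_k$ be complex characters of a finite abelian group $G$, where $k\geq2$, and let $i\in[k]$. Suppose that $w_0,w_1,w_2\in G$ and $c_0,c_1,c_2\in\CC$ satisfy
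\begin{equation}\label{eq:decoder}
  c_0\chi_j(w_0)+c_1\chi_j(w_1)+c_2\chi_j(w_2)=\one[j=i]
  \qquad\text{for all }j\in[k].
\end{equation}
Then there is $u\in G$ such that the numbers $\chi_j(u)$ with $j\neq i$ take at most two values, none of which equals $\chi_i(u)$.
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:decoder} is zero for some $j$ and nonzero for another, so at least two coefficients are nonzero. We may assume that $c_0,c_1\neq0$. If $c_2=0$, replace $w_2$ by $w_0$.

Let $H$ be the subgroup generated by $w_1-w_0$ and $w_2-w_0$. The restriction of $\chi_j$ to $H$ is determined by the pair
\[
  (y_1,y_2):=\bigl(\chi_j(w_1-w_0),\chi_j(w_2-w_0)\bigr),
\]
and this pair satisfies $c_0+c_1y_1+c_2y_2=0$ exactly when $j\neq i$. If $c_2=0$, then $y_2=1$ and the equation determines $y_1$. If $c_2\neq0$, then the equation places $c_1y_1$ on the circle of radius $\abs{c_1}$ about $0$ and on the circle of radius $\abs{c_2}$ about $-c_0$. These circles have distinct centers, so there are at most two choices of $y_1$, and each determines $y_2$.

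Thus the characters $\chi_j/\chi_i$ with $j\neq i$ have at most two distinct restrictions to $H$, and none of them is trivial. A group is not the union of two proper subgroups, so some $u\in H$ lies outside the kernels of these restrictions.
\end{proof}

\begin{remark}\label{rem:noTrinomial}
The same argument shows why Efremenko's decoder has no complex analogue. There the three values to be cancelled are $s$, $s'$ and $s+s'$, where $s$ and $s'$ have coprime additive orders. They would give nontrivial characters $\psi$, $\psi'$ and $\psi\psi'$ of $H$, with $\psi$ and $\psi'$ of coprime orders. These three characters are distinct, whereas at most two are allowed.
\end{remark}

\subsection{Two values modulo a prime power}

We finish with a $p$-adically separating polynomial of degree two, following the method of Babai, Frankl, Kutin and \v{S}tefankovi\v{c} \cite{BFKS}.

\begin{proof}[Proof of Theorem~\ref{thm:pgroup}]
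We may assume that $k\geq2$. The hypothesis says that \eqref{eq:decoder} can be solved for every $i$. Write $G$ as a direct sum of $n$ nontrivial cyclic groups, so that $\abs{G}\geq2^n$, and let $p^K$ be the exponent of $G$. Representing the elements of $G$ by vectors $w\in\ZZ^n$, we can choose $v_1,\dotsc,v_k\in\ZZ^n$ such that $\chi_j(w)=\zeta^{w\cdot v_j}$, where $\zeta$ is a primitive $p^K$-th root of unity.

By Lemma~\ref{lem:twoValues}, for every $i$ there are $u_i\in\ZZ^n$ and integers $s_i,s_i'$, possibly equal and neither divisible by $p^K$, such that
\[
  u_i\cdot(v_j-v_i)\equiv s_i\ \text{ or }\ s_i'\pmod{p^K}
  \qquad\text{for all }j\neq i.
\]
Define a $k$-by-$k$ integer matrix $M$ by
\[
  M_{ij}:=\bigl(u_i\cdot(v_j-v_i)-s_i\bigr)\bigl(u_i\cdot(v_j-v_i)-s_i'\bigr).
\]
Let $\nu$ denote the $p$-adic valuation. On the diagonal, $\nu(M_{ii})=\nu(s_i)+\nu(s_i')$. For $j\neq i$, one factor of $M_{ij}$ is divisible by $p^K$, and the other is congruent to $\pm(s_i-s_i')$ modulo $p^K$. Since $\nu(s_i),\nu(s_i')<K$, we get
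\[
  \nu(M_{ij})\geq K+\min\bigl(\nu(s_i),\nu(s_i')\bigr)>\nu(M_{ii}).
\]
After the $i$-th row is divided by $p^{\nu(M_{ii})}$ for each $i$, the matrix becomes diagonal and invertible modulo $p$. So $M$ has rank $k$ over $\QQ$.

Each row of $M$ lists the values at $v_1,\dotsc,v_k$ of a polynomial of degree at most two in $n$ variables. Hence
\[
  k\leq\binom{n+2}{2}\leq\frac{(n+2)^2}{2},
\]
and $\abs{G}\geq2^n\geq2^{\sqrt{2k}-2}$.
\end{proof}

\begin{remark}
The assumption that $G$ is a $p$-group cannot be dropped. Take the vectors from Proposition~\ref{pro:vectors}, let $\zeta$ be a primitive sixth root of unity, and put $f(w):=\sum_jx_j\zeta^{w\cdot v_j}$ for $w\in\ZZ_6^n$. Then
\[
  \zeta f(w)-(\zeta^3+\zeta^4)f(w+u_i)+f(w+2u_i)
  =(1-\zeta^3)(1-\zeta^4)\,\zeta^{w\cdot v_i}x_i.
\]
So each $x_i$ is a linear combination of three values of $f$, although $\abs{\ZZ_6^n}=\exp(k^{o(1)})$.
\end{remark}

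\begin{thebibliography}{99}

\bibitem{BFKS}
L.~Babai, P.~Frankl, S.~Kutin and D.~\v{S}tefankovi\v{c},
\emph{Set systems with restricted intersections modulo prime powers},
J. Combin. Theory Ser. A \textbf{95} (2001), 39--73.

\bibitem{BBR}
D.~A.~M. Barrington, R.~Beigel and S.~Rudich,
\emph{Representing Boolean functions as polynomials modulo composite numbers},
Comput. Complexity \textbf{4} (1994), 367--382.

\bibitem{BDL}
A.~Bhowmick, Z.~Dvir and S.~Lovett,
\emph{New bounds for matching vector families},
SIAM J. Comput. \textbf{43} (2014), 1654--1683.

\bibitem{BCZ}
B.~Bukh, T.-W. Chao and Z.~Zheng,
\emph{The Oddtown problem modulo a composite number},
arXiv preprint (2025).

\bibitem{CFLWZ}
Y.~M. Chee, T.~Feng, S.~Ling, H.~Wang and L.~F. Zhang,
\emph{Query-efficient locally decodable codes of subexponential length},
Comput. Complexity \textbf{22} (2013), 159--189.

\bibitem{DGY}
Z.~Dvir, P.~Gopalan and S.~Yekhanin,
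\emph{Matching vector codes},
SIAM J. Comput. \textbf{40} (2011), 1154--1178.

\bibitem{DS}
Z.~Dvir and A.~Shpilka,
\emph{Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits},
SIAM J. Comput. \textbf{36} (2007), 1404--1434.

\bibitem{Efremenko}
K.~Efremenko,
\emph{3-query locally decodable codes of subexponential length},
SIAM J. Comput. \textbf{41} (2012), 1694--1703.

\bibitem{Grolmusz}
V.~Grolmusz,
\emph{Superpolynomial size set-systems with restricted intersections mod 6 and explicit Ramsey graphs},
Combinatorica \textbf{20} (2000), 71--85.

\bibitem{KT}
J.~Katz and L.~Trevisan,
\emph{On the efficiency of local decoding procedures for error-correcting codes},
Proc. 32nd ACM Symposium on Theory of Computing (2000), 80--86.

\bibitem{LiSun}
Q.~Li and X.~Sun,
\emph{On the modulo degree complexity of Boolean functions},
Proc. COCOON 2017.

\bibitem{Raghavendra}
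P.~Raghavendra,
\emph{A note on Yekhanin's locally decodable codes},
ECCC Report TR07-016 (2007).

\bibitem{Saraogi}
S.~Saraogi,
\emph{Improved subexponential upper bounds for 3-restricted matching vector families},
arXiv:2608.27859.

\bibitem{SunEtAl}
X.~Sun, Y.~Sun, J.~Wang, K.~Wu, Z.~Xia and Y.~Zheng,
\emph{On the degree of Boolean functions as polynomials over $\ZZ_m$},
arXiv:1910.12458.

\bibitem{Woodruff}
D.~P. Woodruff,
\emph{A quadratic lower bound for three-query linear locally decodable codes over any field},
J. Comput. Sci. Tech. \textbf{27} (2012), 678--686.

\bibitem{Yekhanin}
S.~Yekhanin,
\emph{Towards 3-query locally decodable codes of subexponential length},
J. ACM \textbf{55} (2008), Article 1.

\end{thebibliography}

\end{document}
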